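\documentclass[12pt, reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Aff}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\frakg}{{\mathfrak g}}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\defi}[1]{\textsf{#1}}

\title[Curves with many points]{Curves with many points from a ruled surface}
\author{Claude}
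\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ihara's constant $A(q)$ measures how many rational points a curve of large genus over $\F_q$ can have. It governs the quality of long algebro-geometric codes, and its value is known when $q$ is a square. We construct curves that improve the lower bound of Zink and of Bassa, Beelen, Garcia and Stichtenoth for every $q$ that is neither a square nor a prime, and that improve the class field tower bounds for all primes up to $13$. In particular, algebro-geometric codes beat the Gilbert--Varshamov bound over $\F_{125}$, the one non-prime field for which the comparison was undecided. The curves in each family come from a single matrix of functions on a ruled surface. One fiber of the surface supplies their rational points, and a degree estimate on the whole surface bounds their genera. We work out the construction for matrices of sizes two and three, and for the group $E_6$.
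\end{abstract}

\maketitle

\section{Introduction}

Goppa's construction of codes from algebraic curves created a demand for curves with many points relative to their genus. Write $N_q(g)$ for the largest number of rational points on a smooth, projective, geometrically connected curve of genus $g$ over $\F_q$. Ihara~\cite{Ihara} introduced the constant
\[
A(q) = \limsup_{g \to \infty} \frac{N_q(g)}{g}.
\]
Drinfeld and Vl\u{a}du\c{t}~\cite{DV} proved that $A(q) \le \sqrt q - 1$, and modular curves give equality when $q$ is a square~\cite{Ihara, TVZ}. For $q = p^{2m+1}$ with $p$ prime and $m \ge 1$, the best lower bound we know of is
\begin{equation}
\label{eq:BBGS}
A(q) \ge 2\left(\frac{1}{p^m - 1} + \frac{1}{p^{m+1} - 1}\right)^{-1}.
\end{equation}
It was found by Zink~\cite{Zink} in 1985 for $m = 1$, and by Bassa, Beelen, Garcia and Stichtenoth~\cite{BBGS} in general. In this article we show that~\eqref{eq:BBGS} is never sharp, by a construction that also works over prime fields. The following statement collects Proposition~\ref{prop:rank2} and Theorems~\ref{thm:rank3} and~\ref{thm:E6}.

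\begin{theorem}
\label{thm:main}
Let $q = p^{2m+1}$ with $p$ prime and $m \ge 0$, and put $\ell = p^m$. Then $A(q) \ge 2(q-1)/D$, where
\[
D =
\begin{cases}
\max\left\{4\ell + 2,\ p\ell + 3 + \frac{1}{\ell} + \frac{1}{q}\right\} & \text{if $p$ is odd,}\\[2pt]
3\ell + 2 + \frac{\ell^2}{q+1} & \text{if $p = 2$ and $m \ge 1$,}\\[2pt]
6 & \text{if $q = 2$.}
\end{cases}
\]
For every $p$ and every $m \ge 1$, this bound is strictly larger than~\eqref{eq:BBGS}.
\end{theorem}

For instance, $A(2) \ge 1/3$, $A(3) \ge 6/11$, $A(7) > 1$ and $A(125) > 8.79$; see Table~\ref{table}. The last of these settles a question about codes. It was deduced from~\eqref{eq:BBGS} in~\cite{BBGScodes} that algebro-geometric codes beat the Gilbert--Varshamov bound over every non-prime field with $q \ge 49$, with the possible exception of $q = 125$. We remove the exception in \S\ref{ss:GV}.

\begin{theorem}
\label{thm:GV}
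Over $\F_{125}$, the Tsfasman--Vl\u{a}du\c{t}--Zink bound exceeds the Gilbert--Varshamov bound on a nonempty open interval of relative distances. Consequently, this happens over a non-prime field $\F_q$ if and only if $q \ge 49$.
\end{theorem}

Our construction has a parallel in the work of Salgado, V\'arilly-Alvarado and Voloch~\cite{SVV} on locally recoverable codes. They place a curve on a fibered surface, such as $\Aff^1_x \times \Aff^1_t$, and separate two tasks. Completely split fibers provide the points and the local structure. The surface provides the global parameters, through weighted degree conditions that control what happens at infinity. The tasks separate in a similar way here, but our curves are covers of fibers of the surface instead of curves on it. We take one invertible matrix $\Phi$ of functions on $\Aff^1_x \times \Aff^1_t$, and attach an \'etale cover of $\Aff^1_x$ to each fiber of the projection to $\Aff^1_t$. If $\Phi$ is the identity along the fiber $x = 0$ of the other ruling, then all these covers split completely over $0$. A weighted degree condition on $\Phi$ bounds the ramification at infinity of all of them at once.

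Such matrices are familiar from the theory of $t$-motives and from inverse Galois theory. We discuss these sources, and the relation with~\cite{BBGS}, in \S\ref{ss:compare}, when the notation is in place.

\subsection{Ihara's constant for small fields}

Serre~\cite{Serre} used class field towers to prove that $A(q) \ge c\log q$ for an absolute constant $c > 0$, and refinements of his method have given the best bounds over prime fields. The recursive towers of Bassa and Ritzenthaler~\cite{BR} exist for all $q > 3$, but yield only $A(q) \ge 2/(q-2)$. Table~\ref{table} compares Theorem~\ref{thm:main} with the best earlier bounds known to us. We do not determine $A(q)$ for any non-square $q$, and for large primes Serre's bound remains better than ours, which stays below $2$.

\begin{table}[ht]
\centering
\begin{tabular}{r|ll|r|r}
$q$ & \multicolumn{2}{c|}{earlier bound} & Theorem~\ref{thm:main} & $\sqrt q - 1$\\
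\hline
$2$ & $0.316999$ & \cite{DM} & $1/3 = 0.333$ & $0.414$\\
$3$ & $0.492876$ & \cite{DM} & $6/11 = 0.545$ & $0.732$\\
$5$ & $0.727$ & \cite{AM, Temkine} & $20/23 = 0.869$ & $1.236$\\
$7$ & $0.923$ & \cite{HS} & $14/13 = 1.076$ & $1.645$\\
$11$ & $1.142$ & \cite{HS} & $110/83 = 1.325$ & $2.316$\\
$13$ & $1.333$ & \cite{LM} & $52/37 = 1.405$ & $2.605$\\
\hline
$8$ & $1.5$ & \eqref{eq:BBGS} & $63/38 = 1.657$ & $1.828$\\
$27$ & $3.2$ & \eqref{eq:BBGS} & $26/7 = 3.714$ & $4.196$\\
$32$ & $4.2$ & \eqref{eq:BBGS} & $4.280$ & $4.656$\\
$125$ & $6.857$ & \eqref{eq:BBGS} & $8.791$ & $10.180$\\
$343$ & $10.666$ & \eqref{eq:BBGS} & $13.117$ & $17.520$\\
$3125$ & $40.216$ & \eqref{eq:BBGS} & $48.797$ & $54.901$
\end{tabular}
\medskip
\caption{Lower bounds for $A(q)$, and the upper bound. Decimals are truncated.}
\label{table}
\end{table}

\subsection{Asymptotic bounds for codes}

Evaluating Riemann--Roch spaces at rational points gives arbitrarily long linear codes over $\F_q$ with relative distance at least $\delta$ and rate at least $1 - \delta - 1/A(q) - o(1)$. This is the \defi{Tsfasman--Vl\u{a}du\c{t}--Zink bound}~\cite{TVZ}. The \defi{Gilbert--Varshamov bound} is the rate $1 - H_q(\delta)$, for $0 < \delta < 1 - 1/q$, where
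\[
H_q(\delta) = \delta\log_q(q-1) - \delta\log_q\delta - (1-\delta)\log_q(1-\delta).
\]
We recall the standard way to compare them.

\begin{lemma}
\label{lem:GV}
The first bound exceeds the second on some open interval if and only if $(2 - 1/q)^{A(q)} > q$.
\end{lemma}

\begin{proof}
Their difference is $H_q(\delta) - \delta - 1/A(q)$. This concave function is largest at $\delta = (q-1)/(2q-1)$, where it equals $\log_q(2 - 1/q) - 1/A(q)$.
\end{proof}

\section{Baseline curves from a ruled surface}
\label{s:baseline}

In this section $q$ is any power of a prime $p$. Let $S = \Aff^1_x \times \Aff^1_t$ over $\F_q$, and let
\[
\Phi \in \GL_s(\F_q[x,t])
\]
be an invertible matrix of functions on $S$. We write $\Phi(x)$, leaving $t$ implicit. Call $\Phi$ \defi{admissible} if $\Phi(0) = I$ and $\Phi(1)$ has infinite order in $\GL_s(\F_q[t])$. For $k \ge 0$, put
\[
\Phi_k(x) = \Phi(x)\Phi(x^q)\cdots\Phi(x^{q^{k-1}}).
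\]
Given a real number $a > 0$ and a new variable $y$, let $V[a]$ be the $\F_q[t]$-span of the monomials $x^iy^j$ with $i \le aj$. It is a subring of $\F_q[x,y,t]$. We say that $\Phi$ has \defi{slope at most $a$} if, for every $k$, the entries of
\[
\Psi_k(x,y) := \Phi_k(x+y)\,\Phi_k(x)^{-1}
\]
lie in $V[a]$.

Now fix a nonconstant polynomial $f \in \F_q[t]$; we shall restrict $\Phi$ to the union of fibers $\{f(t) = 0\} \subset S$. Let $G_f$ be the algebraic group over $\F_q$ with
\[
G_f(R) = \GL_s\bigl(R[t]/(f)\bigr)
\]
for every $\F_q$-algebra $R$. The \defi{coordinates} of $Z \in G_f(R)$ are the coefficients of its entries in the basis $1, t, \dots, t^{\deg f - 1}$. They identify $G_f$ with an open subset of an affine space, so $G_f$ is smooth and connected. Its Frobenius map $\sigma$ raises coordinates to the $q$-th power, and leaves $t$ alone. Define
\begin{equation}
\label{eq:curve}
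Y_f = \{(x,Z) \in \Aff^1_x \times G_f : Z = \Phi(x)\,\sigma(Z)\}.
\end{equation}
By Lang's theorem~\cite{Lang}, the map $Z \mapsto Z\sigma(Z)^{-1}$ from $G_f$ to itself is finite, \'etale and surjective, and is a torsor under $G_f(\F_q)$ acting on the right. The projection $Y_f \to \Aff^1_x$ is its pullback along $\Phi$, so it has the same properties.

Suppose that $\Phi$ is admissible, and let $Y_f^0$ be the connected component of $Y_f$ through the point $(0,I)$. It is a smooth curve, and it is geometrically connected because it has a rational point. The map $Y_f^0 \to \Aff^1_x$ is an \'etale Galois cover; call its degree $n_f$. Let $C_f$ be the smooth projective model of $Y_f^0$, and let $g_f$ be its genus.

The fibers $x = 0$ and $x = 1$ of $S$ tell us about the points of $C_f$.

\begin{lemma}
\label{lem:points}
Let $\Phi$ be admissible.
\begin{enumerate}
\item There are $n_f$ points of $C_f$ above $x = 0$, and all are rational over $\F_q$.
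\item The degree of any closed point of $C_f$ above $x = 1$ is the order of $\Phi(1)$ modulo $f$.
\item This order, and hence $n_f$, tends to infinity with $\deg f$.
\end{enumerate}
\end{lemma}

\begin{proof}
At $x = 0$, equation~\eqref{eq:curve} reads $Z = \sigma(Z)$. As the cover is \'etale, this proves (1). At $x = 1$ we have $Z = \Phi(1)^k\sigma^k(Z)$ for all $k$. Thus $\sigma^k(Z) = Z$ exactly when $\Phi(1)^k \equiv I \bmod f$, which is (2). For each fixed $k \ge 1$ the matrix $\Phi(1)^k - I$ is nonzero, so it is nonzero modulo any $f$ of large degree. Finally, the degree of a point above $x = 1$ is at most $n_f$.
\end{proof}

The slope is a property of $\Phi$ on the whole surface, and does not involve $f$. It controls the genus.

\begin{lemma}
\label{lem:genus}
If $\Phi$ is admissible and has slope at most $a$, then $2g_f - 2 \le an_f - 1$.
\end{lemma}

\begin{proof}
Let $K$ be the function field of $C_f$, and let $Z \in G_f(K)$ be the generic solution of~\eqref{eq:curve}. The extension $K/\F_q(x)$ is finite and separable, and $K$ is generated as an $\F_q(x)$-algebra by the coordinates of $Z$. By Hensel's lemma, there is a unique homomorphism of $\F_q$-algebras
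\[
\tau\colon K \to K[[y]] \qquad\text{with}\qquad \tau(x) = x + y, \quad \tau(h) \equiv h \bmod y \quad (h \in K).
\]
This is the Taylor expansion; the coefficient of $y$ in $\tau(h)$ is $dh/dx$.

Iterating~\eqref{eq:curve} gives $Z = \Phi_k(x)\sigma^k(Z)$. Apply $\tau$ to each coordinate. Since $\tau(h^{q^k}) \equiv h^{q^k} \bmod y^{q^k}$ for every $h \in K$, we obtain
\begin{equation}
\label{eq:taylor}
\tau(Z) \equiv \Phi_k(x+y)\,\sigma^k(Z) = \Psi_k(x,y)\,Z \pmod{y^{q^k}}.
\end{equation}
Given $j$, take $k$ with $q^k > j$. Multiplication by $t$ modulo $f$ acts on coordinates by a matrix over $\F_q$. Therefore~\eqref{eq:taylor} shows that, for any coordinate $z$ of $Z$, the coefficient of $y^j$ in $\tau(z)$ is an $\F_q$-linear combination of terms
\begin{equation}
\label{eq:terms}
x^iz', \qquad\text{with $i \le aj$ and $z'$ a coordinate of $Z$.}
\end{equation}

Let $P$ be a closed point of $C_f$ above $x = \infty$, with local ring $\calO_P$, and put $e_P = -\ord_P(x)$. Fix a real number $b > ae_P$, and consider the ring
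\[
\calB = \Bigl\{\sum_j c_jy^j \in K[[y]] : \ord_P(c_j) + bj \to \infty\Bigr\}.
\]
By Gauss's lemma, $w(\sum c_jy^j) = \min_j(\ord_P(c_j) + bj)$ satisfies $w(FG) = w(F) + w(G)$ on $\calB$. We claim that $\tau(K) \subset \calB$. For the coordinates of $Z$ this follows from~\eqref{eq:terms}. If $h \in \F_q[x]$ is nonzero, then $\tau(h) = h(x+y)$ is a polynomial in $y$ whose coefficients have degree at most $\deg h$ in $x$. Hence $\tau(h) \in h\cdot(1 + y\calO_P[y])$, and both $\tau(h)$ and $\tau(1/h) \in h^{-1}\calO_P[[y]]$ belong to $\calB$. These elements generate $K$ as a ring, so the claim holds.

Let $\pi \in K$ be a uniformizer at $P$. Both $\tau(\pi)$ and $\tau(1/\pi)$ lie in $\calB$. Looking at the linear term of the first and the constant term of the second, we find
\[
\ord_P(d\pi/dx) + b \ \ge\ w(\tau(\pi)) \ =\ -w(\tau(1/\pi)) \ \ge\ 1.
\]
Letting $b$ decrease to $ae_P$ gives $\ord_P(dx) \le ae_P - 1$. The differential $dx$ has no zeros or poles on $Y_f^0$, which is \'etale over $\Aff^1_x$. We conclude that
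\[
2g_f - 2 = \sum_{P \mid \infty} \ord_P(dx)\deg P \le \sum_{P \mid \infty}(ae_P - 1)\deg P \le an_f - 1. \qedhere
\]
\end{proof}

\begin{proposition}
\label{prop:criterion}
If there is an admissible matrix over $\F_q[x,t]$ of slope at most $a$, then $A(q) \ge 2/a$.
\end{proposition}

\begin{proof}
Let $\deg f \to \infty$. By Lemma~\ref{lem:points}, $\#C_f(\F_q) \ge n_f \to \infty$, so $g_f \to \infty$ by the Weil bound. By Lemma~\ref{lem:genus}, $\#C_f(\F_q)/g_f \ge 2n_f/(an_f + 1)$, which tends to $2/a$.
\end{proof}

\begin{example}
\label{ex:baseline}
Every $\Phi$ has finite slope. Indeed, put $\Delta = \deg_x\Phi + \deg_x\Phi^{-1}$, where the degree of a matrix is the largest degree of an entry. We have
\[
\Psi_{k+1} = \Psi_k\cdot\Bigl(\Phi_k(x)\,\Psi_1(x^{q^k},y^{q^k})\,\Phi_k(x)^{-1}\Bigr).
\]
The factor in parentheses is congruent to $I$ modulo $y^{q^k}$, and has degree at most $\Delta(1 + q + \dots + q^k)$ in $x$. So $\Phi$ has slope at most $\Delta q/(q-1)$. The matrix
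\[
\Phi = \begin{pmatrix} 1 & x\\ 0 & 1\end{pmatrix}\begin{pmatrix} 1 & 0\\ tx & 1\end{pmatrix}
\]
has $\Delta = 4$. It is admissible, because $\Tr\Phi(1) = 2 + t$, whereas a matrix of finite order has trace algebraic over $\F_q$. This gives the \defi{baseline bound} $A(q) \ge (q-1)/(2q)$ for all $q$.
\end{example}

\section{Curves from products of unipotent matrices}
\label{s:unipotent}

To lower the slope, we build $\Phi$ from one-parameter unipotent groups, evaluated at $p$-power powers of $x$. Each factor is then additive in $x$, and its contribution to the slope can be computed separately.

\subsection{General construction}
\label{ss:general}

Let $N_1, \dots, N_h$ be nilpotent $s \times s$ matrices over $\Q[t]$ such that each $u_j(z) = \exp(zN_j)$ has entries in $\Z_{(p)}[z,t]$. Let $e_1, \dots, e_h$ be powers of $p$, with $1$ allowed. We take
\begin{equation}
\label{eq:product}
\Phi(x) = u_1(x^{e_1})\cdots u_h(x^{e_h}) \bmod p,
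\end{equation}
so that $\Phi(0) = I$. Extend the data to all $j \ge 1$ by $N_{j+h} = N_j$ and $e_{j+h} = qe_j$, and set
\[
P_j(x) = u_1(x^{e_1})\cdots u_j(x^{e_j}), \qquad M_j = P_{j-1}(x)\,N_j\,P_{j-1}(x)^{-1},
\]
with $P_0 = I$. Thus $\Phi_k$ is the reduction of $P_{kh}$.

\begin{lemma}
\label{lem:slope}
If $\deg_x M_j \le ae_j$ for all $j \ge 1$, then $\Phi$ has slope at most $a$.
\end{lemma}

\begin{proof}
The matrix
\[
W_j = P_{j-1}(x)\,u_j(y^{e_j})\,P_{j-1}(x)^{-1} = \sum_{i \ge 0} y^{ie_j}\frac{M_j^i}{i!}
\]
has $p$-integral entries by the first expression. By the second, its reduction has entries in $V[a]$. Modulo $p$ we have $(x+y)^{e_j} = x^{e_j} + y^{e_j}$, and so
\[
P_j(x+y)P_j(x)^{-1} \equiv P_{j-1}(x+y)\,u_j(y^{e_j})\,P_{j-1}(x)^{-1} = P_{j-1}(x+y)P_{j-1}(x)^{-1}\,W_j.
\]
Hence $\Psi_k$ is the reduction of $W_1\cdots W_{kh}$, and its entries lie in the ring $V[a]$.
\end{proof}

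We write $E_{ij}$ for the matrix with a $1$ in position $(i,j)$ and zeros elsewhere.

\subsection{A coarse construction}

We first insert a power of Frobenius in the matrix of Example~\ref{ex:baseline}.

\begin{proposition}
\label{prop:rank2}
Write $q = \ell\ell'$, where $\ell \le \ell'$ are powers of $p$. The matrix
\[
\Phi = \begin{pmatrix} 1 & x\\ 0 & 1\end{pmatrix}\begin{pmatrix} 1 & 0\\ tx^{\ell} & 1\end{pmatrix}
\]
is admissible, and has slope at most $2(\ell'+1)/(q-1)$. Hence
\[
A(q) \ge \frac{q-1}{\ell'+1}.
\]
In particular, $A(2) \ge 1/3$.
\end{proposition}

\begin{proof}
The trace of $\Phi(1)$ is again $2 + t$. We are in the setting of \S\ref{ss:general}, with $N_1 = E_{12}$, $N_2 = tE_{21}$ and exponents $1, \ell, q, \ell q, q^2, \dots$. Each $u_j(\pm z)$ is linear in $z$, so $\deg_x M_j \le 2(e_1 + \dots + e_{j-1})$. If $j = 2k+1$, then $e_j = q^k$ and
\[
e_1 + \dots + e_{j-1} \le \frac{\ell+1}{q-1}\,q^k \le \frac{\ell'+1}{q-1}\,e_j.
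\]
If $j = 2k+2$, then $e_j = \ell q^k$ and
\[
e_1 + \dots + e_{j-1} \le \left(\frac{\ell+1}{q-1} + 1\right)q^k = \frac{\ell'+1}{q-1}\,e_j.
\]
Now apply Lemma~\ref{lem:slope} and Proposition~\ref{prop:criterion}. For $q = 2$, take $\ell = 1$ and $\ell' = 2$.
\end{proof}

\begin{remark}
When $q$ is a square, the choice $\ell = \ell'$ recovers the bound $A(q) \ge \sqrt q - 1$ of~\cite{Ihara, TVZ}, for which Garcia and Stichtenoth~\cite{GS} gave explicit towers. In view of the Drinfeld--Vl\u{a}du\c{t} bound, the constant $2$ in Proposition~\ref{prop:criterion} is best possible.
\end{remark}

\subsection{Refining the construction}

If $q$ is not a square, then $\ell' \ge p\ell$, and the two factors above contribute unequally to the slope: about $2\ell/q$ and $2\ell'/q$. The two coefficients $2$ are the degrees in $z$ of $u_2(z)N_1u_2(-z)$ and of $u_1(z)N_2u_1(-z)$. With $3 \times 3$ matrices we can make these degrees $4$ and $1$, which offsets part of the imbalance.

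\begin{theorem}
\label{thm:rank3}
Let $p$ be odd, $\ell = p^m$ with $m \ge 0$, and $q = p\ell^2$. The matrix
\[
\Phi = \begin{pmatrix} 1 & 0 & 0\\ 0 & 1 & 0\\ tx & 0 & 1\end{pmatrix}
\begin{pmatrix} 1 & x^{\ell} & x^{2\ell}/2\\ 0 & 1 & x^{\ell}\\ 0 & 0 & 1\end{pmatrix}
\]
is admissible, and has slope at most $D/(q-1)$, where
\[
D = \max\left\{4\ell + 2,\ p\ell + 3 + \frac1\ell + \frac1q\right\}.
\]
Hence $A(q) \ge 2(q-1)/D$.
\end{theorem}

\begin{example}
\label{ex:125}
For $q = 125$ we get $D = 28.208$ and $A(125) \ge 15500/1763 > 8.79$, while~\eqref{eq:BBGS} gives $48/7$. For $m = 0$ the theorem reads
\[
A(p) \ge \frac{2p(p-1)}{p^2 + 4p + 1},
\]
which is greater than $1$ for every prime $p \ge 7$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:rank3}]
The trace of $\Phi(1)$ is $3 + t/2$, so $\Phi$ is admissible. It has the form~\eqref{eq:product}, with
\[
N_1 = tE_{31}, \qquad N_2 = E_{12} + E_{23}, \qquad e_1 = 1, \qquad e_2 = \ell.
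\]
The matrices $u_1(\pm z)$ and $u_2(\pm z)$ have degrees $1$ and $2$ in $z$. Therefore $P_{2k}$ and its inverse have degree in $x$ at most
\[
d_k := (2\ell+1)(1 + q + \dots + q^{k-1}) \le \frac{2\ell+1}{q-1}\,q^k.
\]
For odd indices this gives
\[
\deg_x M_{2k+1} \le 2d_k \le \frac{4\ell+2}{q-1}\,e_{2k+1}.
\]

For even indices we use the identity
\begin{equation}
\label{eq:linear}
u_1(z)\,N_2\,u_1(-z) = E_{12} + E_{23} + tz(E_{32} - E_{21}),
\end{equation}
in which there is no quadratic term because $E_{31}N_2E_{31} = 0$. In particular, $\deg_x M_2 = 1$, which is at most $De_2/(q-1)$ since $D\ell \ge q$. Now let $k \ge 1$, so that
\[
M_{2k+2} = P_{2k-1}\cdot u_2(x^{\ell q^{k-1}})\Bigl(u_1(x^{q^k})\,N_2\,u_1(-x^{q^k})\Bigr)u_2(-x^{\ell q^{k-1}})\cdot P_{2k-1}^{-1}.
\]
Column $i$ of $u_2(z)$ has degree $i - 1$, and row $j$ of $u_2(-z)$ has degree $3 - j$. Thus $u_2(z)E_{ij}u_2(-z)$ has degree $2 + i - j$ in $z$, which is at most $3$ for each $E_{ij}$ occurring in~\eqref{eq:linear}. Also, $P_{2k-1}$ and its inverse have degree at most $d_k - 2\ell q^{k-1}$. Hence
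\[
\deg_x M_{2k+2} \le q^k + 3\ell q^{k-1} + 2(d_k - 2\ell q^{k-1}) = q^k - \ell q^{k-1} + 2d_k.
\]
Dividing by $e_{2k+2} = \ell q^k$, and using $q/\ell = p\ell$, we obtain
\[
\frac{\deg_x M_{2k+2}}{e_{2k+2}} \le \frac1\ell - \frac1q + \frac{4\ell+2}{\ell(q-1)} = \frac{1}{q-1}\left(p\ell + 3 + \frac1\ell + \frac1q\right).
\]
The theorem follows from Lemma~\ref{lem:slope} and Proposition~\ref{prop:criterion}.
\end{proof}

\subsection{The towers of Bassa, Beelen, Garcia and Stichtenoth}
\label{ss:compare}

Zink obtained his bound from degenerations of Shimura surfaces. An explicit tower attaining it over every cubic field was given in~\cite{BGS}. The towers of~\cite{BBGS} are recursive, and parametrize certain Drinfeld modules of higher rank together with isogenies; their rational points are supersingular. Our point $x = 0$ plays the part of a supersingular point. Because we ask for neither a recursion nor a family of Drinfeld modules, we are free to choose $\Phi$ to fit the field.

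Let us verify the last assertion of Theorem~\ref{thm:main}. Suppose that $m \ge 1$, and put $\rho = (p\ell-1)/(\ell-1) > p$. The right side of~\eqref{eq:BBGS} is $2(q-1)/D_0$, where
\[
D_0 = \frac{q-1}{\ell-1} + \frac{q-1}{p\ell-1} = (p+1)\ell + \rho + \frac1\rho > (p+1)\ell + p + \frac1p.
\]
If $p$ is odd, this exceeds both $4\ell + 2$ and $p\ell + 4$. If $p = 2$, it exceeds $3\ell + 5/2$, while $\ell^2/(q+1) < 1/2$. In either case $D < D_0$. For $p = 2, 3$ the gain is in lower order terms. For fixed $p \ge 5$ it is in the leading term, since $D_0/D \to (p+1)/p$ as $m \to \infty$. For large odd powers of $5$, the lower bound rises from about $74\%$ to about $89\%$ of $\sqrt q - 1$.

Several of our tools come from earlier work. Pulling back Lang's isogeny to produce covers of the affine line is the method of Nori~\cite{Nori}; see Matzat~\cite{Matzat} for the Galois theory of such Frobenius equations. Equations with a parameter $t$ fixed by Frobenius are those of Anderson's $t$-motives~\cite{Anderson}, and~\eqref{eq:curve} is the analogue of a level structure. Bounds on wild ramification that are independent of the level are known for the torsion of Drinfeld modules~\cite{Gardeyn}. Lemma~\ref{lem:genus} is an elementary case of the principle, found in Fontaine~\cite{Fontaine} and Abbes--Saito~\cite{AS}, that ramification is measured by the size of the discs on which solutions can be continued. What we add is the use of these tools to count points, and matrices whose slopes are small enough to improve the bounds on $A(q)$.

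\section{Curves in characteristic two: the group $E_6$}
\label{s:E6}

Throughout this section, $\ell = 2^m \ge 2$ and $q = 2\ell^2$. To improve on~\eqref{eq:BBGS} we need a slope of about $3\ell/q$, while Proposition~\ref{prop:rank2} gives about $4\ell/q$. We get there with seven factors.

\subsection{The affine root system}

Let $\frakg$ be the split simple Lie algebra of type $E_6$ over $\Q$, with a Chevalley basis whose root vectors are $X_\beta$. Normalize the inner product so that $(\beta,\beta) = 2$ for all roots. We use the following facts from~\cite[Chapter~4]{Carter}. If $(\beta,\beta') = -1$, then $[X_\beta,X_{\beta'}] = \pm X_{\beta+\beta'}$. The operator $(\ad X_\beta)^2/2$ sends $X_{-\beta}$ to $-X_\beta$ and kills all other basis vectors. The automorphism $\exp(z\ad X_\beta)$ has entries in $\Z[z]$.

We grade $\frakg[t,t^{-1}]$ by giving $t^kX_\beta$ the \defi{weight} $\beta + k\delta$, and $t^kH$ the weight $k\delta$ for $H$ in the Cartan subalgebra. (In this section only, $\delta$ denotes the null root.) Let $\theta$ be the highest root. The \defi{simple weights} are the six simple roots and $\delta - \theta$. For a simple weight $\alpha$ we write $X_\alpha$ for its weight vector, with $X_{\delta-\theta} = tX_{-\theta}$. The simple weights are the nodes of the extended Dynkin diagram, which has a center $\gamma$ and three arms
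\[
\gamma \ \text{---}\ \mu_i \ \text{---}\ \lambda_i \qquad (i = 1,2,3).
\]
We have
\[
\delta = 3\gamma + 2(\mu_1 + \mu_2 + \mu_3) + (\lambda_1 + \lambda_2 + \lambda_3).
\]
The nonzero weights form the affine root system $E_6^{(1)}$, so they have the following properties~\cite[\S1.3, Lemma~1.6, \S7.4]{Kac}. Each is an integer combination of simple weights, with coefficients all $\ge 0$ or all $\le 0$. Its support in the diagram is connected. If the support is a single node $\alpha$, the weight is $\pm\alpha$. Note also that the set of weights is stable under adding $\pm\delta$.

The \defi{height} of a weight is the sum of its coefficients; thus $\delta$ has height $12$. Put
\[
U_0(z) = \exp(z\ad X_\gamma), \qquad U_1(z) = \prod_{i=1}^3\exp(z\ad X_{\mu_i}), \qquad U_2(z) = \prod_{i=1}^3\exp(z\ad X_{\lambda_i}).
\]
Factors attached to nonadjacent nodes commute. In each $U_j(z)$, the coefficient of $z^i$ raises heights by exactly $i$. We omit the arguments of these operators when they do not matter.

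\begin{lemma}
\label{lem:heights}
Let $v$ be a weight vector of height $\eta$.
\begin{enumerate}
\item The components of $U_1v$ and $U_2v$ have height at most $\eta + 3$. A component of height $\eta + 3$ comes from applying each of the three operators $\ad X_\alpha$ involved exactly once.
\item The components of $U_0v$ have height at most $\eta + 2$, and at most $\eta + 1$ unless $\eta \equiv -1 \bmod 12$.
\item If $\eta < 12k$ and $U_2U_0v$ has a nonzero component of height $\eta' > 12k$, then $\eta = 12k-1$ and $\eta' = 12k+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta$ be the weight of $v$, and let $\alpha$ be a simple weight. We have $(\ad X_\alpha)^3 = 0$, and $(\ad X_\alpha)^2v = 0$ unless $\beta \equiv -\alpha \bmod \delta$. In the latter case $\eta \equiv -1 \bmod 12$, and $\ad X_{\alpha'}$ kills $v$ for every other simple weight $\alpha'$, because $\alpha' - \alpha$ is not a weight. This proves (1) and (2).

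For (3), let $\beta'$ be the weight of the component. The coefficients of $\beta - k\delta$ are all $\le 0$, and those of $\beta' - k\delta$ are all $\ge 0$. These two weights have the same coefficient at each $\mu_i$, so that coefficient is zero. Removing the $\mu_i$ from the diagram leaves isolated nodes, so each of the two weights is supported on one node. Their heights are therefore $-1$ and $1$.
\end{proof}

\subsection{The construction}

\begin{theorem}
\label{thm:E6}
The matrix $\Phi = U_0(x)\,U_1(x^{\ell})\,U_2(x^{\ell^2}) \bmod 2$ in $\GL_{78}(\F_q[x,t])$ is admissible, and has slope at most
\[
a = \frac{1}{q-1}\left(3\ell + 2 + \frac{\ell^2}{q+1}\right).
\]
Hence $A(q) \ge 2/a$.
\end{theorem}

\begin{proof}
We begin with the slope. The matrix $\Phi$ has the form~\eqref{eq:product} with seven factors, and each $N_j$ is $\ad X_\alpha$ for a simple weight $\alpha$. Since $P_{j-1}$ is an automorphism of Lie algebras, $M_j = \ad(P_{j-1}X_\alpha)$. By Lemma~\ref{lem:slope}, it is enough to prove that
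\begin{equation}
\label{eq:goal}
\deg_x(P_{j-1}X_\alpha) \le ae_j.
\end{equation}

The factors of $P_{j-1}$ that belong to the same block $U_i$ as the $j$-th factor fix $X_\alpha$. The remaining blocks act one after another, from right to left. Write their arguments, in this order, as $x^{c_1e_j}, x^{c_2e_j}, \dots$, so that $c_1 > c_2 > \cdots$. Expand each block in powers of its argument. A nonzero term of the result passes through heights $1 = \eta_0 \le \eta_1 \le \cdots$, and has degree $e_j\sum_i(\eta_i - \eta_{i-1})c_i$ in $x$. As the $c_i$ decrease, summation by parts shows that this quantity can only grow if we replace the $\eta_i$, $i \ge 1$, by a nondecreasing sequence of upper bounds. It grows again if we continue the sequence indefinitely. We find such upper bounds in three cases.

\begin{itemize}
\item $\alpha = \gamma$. The first six steps are as follows.
\[
\renewcommand{\arraystretch}{1.3}
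\begin{array}{c|cccccc}
\text{block} & U_2 & U_1 & U_0 & U_2 & U_1 & U_0\\
\hline
c_i & \frac12 & \frac{1}{2\ell} & \frac1q & \frac{1}{2q} & \frac{1}{2\ell q} & \frac{1}{q^2}\\
\eta_i \le & 1 & 4 & 5 & 8 & 11 & 13
\end{array}
\]
The first bound holds because $U_2$ fixes $X_\gamma$, and the others follow from Lemma~\ref{lem:heights}(1) and~(2). By Lemma~\ref{lem:heights}(3), the height is still at most $13$ after the next $U_2$. The same reasoning now applies again. So the table repeats forever, with $12$ added to the heights and the $c_i$ divided by $q^2$ each time. Using $1/(2\ell) = \ell/q$, the resulting sum is
\begin{equation}
\label{eq:center}
\frac{q^2}{q^2-1}\left(\frac{3}{2\ell} + \frac{5}{2q} + \frac{3}{2\ell q} + \frac{2}{q^2}\right) = \frac{(3\ell+2)(q+1) + \ell^2}{q^2-1} = a.
\end{equation}

\medskip
\item $\alpha = \mu_1$, and likewise $\mu_2$ and $\mu_3$. Here we have the following table.
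\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccc}
\text{block} & U_0 & U_2 & U_1 & U_0 & U_2 & U_1 & U_0\\
\hline
c_i & \frac1\ell & \frac{1}{2\ell} & \frac1q & \frac{1}{\ell q} & \frac{1}{2\ell q} & \frac{1}{q^2} & \frac{1}{\ell q^2}\\
\eta_i \le & 2 & 3 & 5 & 6 & 8 & 11 & 13
\end{array}
\]
Indeed, supports are connected, so after two steps the weight is a positive root of the system of type $A_3$ spanned by $\gamma, \mu_1, \lambda_1$. It remains one after the factor of $U_1$ attached to $\mu_1$, so its coefficients are at most $1$. The other two factors add $\mu_2$ and $\mu_3$ at most once each, and then $U_0$ adds $\gamma$ at most once. This gives the bounds $5$ and $6$. After the next $U_2$ the coefficient of $\gamma$ is still at most $2$. The weight is then at most $\delta$ in every coefficient, so its height is at most $2 + 3 + 3 = 8$. From here on we argue as in the first case: the table is followed by the sequence for $\gamma$, with $12$ added to the heights and the $c_i$ divided by $\ell q^2$. The sum is
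\[
a' = \frac{3}{2\ell} + \frac2q + \frac{2}{\ell q} + \frac{3}{q^2} + \frac{2+a}{\ell q^2}.
\]
By~\eqref{eq:center}, $a = \frac{3}{2\ell} + \frac{5}{2q} + \frac{3}{2\ell q} + \frac{2+a}{q^2}$. Since $\ell \ge 2$, it follows that
\[
q^2(a - a') = \ell^2 - \ell - 3 + (2+a)\left(1 - \frac1\ell\right) \ge 0.
\]

\medskip
\item $\alpha = \lambda_1$, and likewise $\lambda_2$ and $\lambda_3$. The first three blocks are $U_1, U_0, U_2$, with $c_i = 1/\ell,\ 1/\ell^2,\ 1/q$. They keep the weight in the same system of type $A_3$, and the heights are at most $2, 3, 3$. We then follow the second table from its third column on, with the $c_i$ divided by $\ell$. The sum is
\[
a'' = \frac1\ell\left(1 + a' - \frac{1}{2\ell}\right).
\]
We have $(\ell-1)a \ge 3(\ell-1)/(2\ell) \ge 1 - 1/(2\ell)$ and $a' \le a$, so $a'' \le a$.
\end{itemize}
This proves~\eqref{eq:goal}.

It remains to see that $\Phi(1)$ has infinite order. It is conjugate to the reduction of $T = U_2(1)U_0(1)U_1(1)$. We claim that
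\begin{equation}
\label{eq:top}
T^{2k}X_\gamma = \pm t^kX_\gamma + (\text{terms of height at most } 12k).
\end{equation}
Assume this for some $k \ge 0$. The operator $T^2$ applies $U_1, U_0, U_2, U_1$ and then $U_2U_0$. By Lemma~\ref{lem:heights}, the first four blocks take the terms of height at most $12k$ to terms of height at most $12k + 10$. They take $t^kX_\gamma$ to terms of height at most $12k + 11$. This height is reached in just one way, by adding in turn
\[
\mu_1,\ \mu_2,\ \mu_3,\ \gamma,\ \lambda_1,\ \lambda_2,\ \lambda_3,\ \mu_1,\ \mu_2,\ \mu_3
\]
to the weight $\gamma + k\delta$. At each of these ten additions, the simple weight being added has inner product $-1$ with the current weight. So all the structure constants are $\pm1$, and the resulting term is $\pm t^{k+1}X_{-\gamma}$. The block $U_2$ fixes this term and commutes with $U_0$, and $U_0$ sends it to $\pm t^{k+1}X_\gamma$ plus lower terms. By Lemma~\ref{lem:heights}(3), $U_2U_0$ takes all other terms to height at most $12k + 12$. This proves~\eqref{eq:top} by induction.

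The vectors $T^{2k}X_\gamma$ are therefore pairwise distinct modulo $2$, and $\Phi$ is admissible. The bound on $A(q)$ follows from Proposition~\ref{prop:criterion}.
\end{proof}

\section{Codes from the curves}

\subsection{The Gilbert--Varshamov bound}
\label{ss:GV}

We can now complete the comparison of~\cite{BBGScodes}.

\begin{proof}[Proof of Theorem~\ref{thm:GV}]
By Example~\ref{ex:125}, $A(125) > 8$. Hence
\[
(2 - 1/125)^{A(125)} > 1.9^8 > 125,
\]
and Lemma~\ref{lem:GV} applies. All other non-prime $q \ge 49$ are covered by~\cite{TVZ, BBGScodes}. The non-prime values below $49$ are $4, 8, 9, 16, 25, 27$ and $32$. Each satisfies $2^{\sqrt q - 1} < q$, so the criterion of Lemma~\ref{lem:GV} fails by the Drinfeld--Vl\u{a}du\c{t} bound.
\end{proof}

\subsection{Locally recoverable codes}

We close by returning to the codes of~\cite{SVV}. A code has \defi{locality} $r$ if each coordinate of a codeword is determined by some fixed set of $r$ other coordinates. Following Barg, Tamo and Vl\u{a}du\c{t}~\cite{BTV}, we take these sets inside the fibers of a map of curves. The freedom to choose $f$ lets us prescribe the degree of that map.

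\begin{proposition}
Suppose that there is an admissible matrix over $\F_q[x,t]$ of slope at most $a$. For every $r \ge 1$ and $0 < \delta < 1$, there are linear codes over $\F_q$ with locality $r$ and arbitrarily large length $n$, whose dimension $k$ and minimum distance $d$ satisfy
\begin{align*}
d &\ge \delta n,\\
k &\ge \left(\frac{r}{r+1}(1-\delta) - \frac a2\right)n - r - 1.
\end{align*}
In particular, for non-square $q$ one may take $a = D/(q-1)$, with $D$ as in Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
Let $\chi(z,t)$ be the characteristic polynomial of $\Phi(1)$. It involves $t$, since otherwise the powers of $\Phi(1)$ would lie in a finite set by the Cayley--Hamilton theorem. So $\chi(\zeta,t)$ has a root $t_0 \in \overline{\F}_q$ for all but finitely many $\zeta \in \overline{\F}_q^\times$. Choose such a $\zeta$ whose order is divisible by the prime-to-$p$ part of $r+1$, and let $f_0$ be the minimal polynomial of $t_0$. The order of $\Phi(1)$ modulo $f_0$ is a multiple of the order of $\zeta$. Its order modulo $f = f_0^i$ is this number times a power of $p$, and tends to infinity with $i$. For large $i$ it is thus divisible by $r+1$. By Lemma~\ref{lem:points}(2), a decomposition group above $x = 1$, which is cyclic, then contains a subgroup $\Gamma$ of order $r+1$.

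Let $\varphi\colon C_f \to C' = C_f/\Gamma$ be the quotient map. The $n = n_f$ rational points above $x = 0$ are partitioned into fibers of $\varphi$, each of size $r+1$. As $C'$ has a rational point, it has a divisor $G$ of degree $\lfloor(1-\delta)n/(r+1)\rfloor$, and by weak approximation we may assume that $\varphi^*G$ avoids these $n$ points. We evaluate at them the functions in the kernel
\[
V = \ker\bigl(\Tr\colon \calL(C_f,\varphi^*G) \to \calL(C',G)\bigr)
\]
of the trace map between Riemann--Roch spaces. The values of an element of $V$ on each fiber sum to zero, so the code has locality $r$. A nonzero element of $V$ vanishes at no more than $\deg\varphi^*G \le (1-\delta)n$ of the points. Hence evaluation is injective and $d \ge \delta n$. Finally, Riemann's inequality gives
\[
k \ge \bigl((r+1)\deg G + 1 - g_f\bigr) - (\deg G + 1) = r\deg G - g_f,
\]
and $g_f \le (an+1)/2$ by Lemma~\ref{lem:genus}.
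\end{proof}

\end{document}
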